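\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[letterpaper,margin=1in]{geometry}
\parskip\smallskipamount

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\scT}{\mathscr{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\negl}{\mathrm{negl}}
\newcommand{\Near}{\mathrm{Near}}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\Below}{\mathrm{Below}}
\newcommand{\Return}{\mathrm{Return}}
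\DeclareMathOperator{\Var}{Var}

\begin{document}
\title[Bigeodesics at exceptional times]{Existence of bigeodesics at exceptional times in dynamical Brownian last passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We let each Brownian motion of Brownian last passage percolation evolve as a random string, that is, by the additive stochastic heat equation. We prove that there are almost surely exceptional times at which a non-trivial bi-infinite geodesic exists, and that they form a dense set of Hausdorff dimension exactly $1/2$. For the Ornstein--Uhlenbeck dynamics with $d$ parameters and Hurst index $H$, we show that the exceptional set has dimension $d-2H$ if $d\geq 2H$ and is empty otherwise. Thus the usual Ornstein--Uhlenbeck dynamics lies exactly at the threshold for the appearance of bigeodesics.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
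\tableofcontents

\section{Introduction}

In exponential last passage percolation (LPP), the vertices of $\ZZ^2$ carry independent exponential weights. The passage time between two ordered vertices is the largest weight collected by an up-right path joining them, and an optimal path is a geodesic. This model and its semi-discrete relative, Brownian LPP (BLPP), are central examples in the Kardar--Parisi--Zhang (KPZ) class; see \cite{DOV22}. A bigeodesic is a doubly infinite path all of whose finite portions are geodesics. Horizontal and vertical lines are trivial examples, and one expects no others. This is a theorem for exponential LPP \cite{BHS22,BBS20}, and the recent preprint \cite{Ope26} treats planar first passage percolation.

When the environment evolves in a stationary way, an event of probability zero can still occur at random times. The model case is dynamical critical percolation \cite{HPS97}. On the triangular lattice, it has exceptional times with an infinite cluster \cite{SS10}, and these have dimension $31/36$ \cite{GPS10}. The mechanism is noise sensitivity, and LPP is also sensitive to noise \cite{Cha14,GH24,ADS24,AHT26,Bha26b}. This led Bhatia \cite{Bha25b} to ask whether bigeodesics appear at exceptional times in dynamical LPP, and what the dimension of the set $\scT$ of such times is.

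The results on this question concern dynamics which resample the environment at rate one. For exponential LPP, \cite{Bha25b} shows that, with probability at least $c/\log n$, the origin lies at some time in $[0,1]$ in the middle of a geodesic of length $n$. For BLPP, \cite{Bha25a} proves $\dim\scT\leq1/2$ by counting geodesic switches, and \cite{Bha26a} improves this to $\dim\scT=0$. None of these works produces a bigeodesic. To our knowledge, exceptional times of this kind have not been shown to exist for any dynamics on a planar model with KPZ fluctuations.

In this paper, we prove that they do exist when the lines of BLPP follow the standard Langevin dynamics of Brownian motion, and we find their dimension (Theorem \ref{thm:string}). We also locate the threshold for existence in a family which contains the Ornstein--Uhlenbeck dynamics of \cite{GH24} (Theorem \ref{thm:ou}).

\subsection{Dynamical BLPP}
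Let $\{W_k\}_{k\in\ZZ}$ be independent two-sided standard Brownian motions, which we call lines. For integers $k<l$, a staircase from $(x,k)$ to $(y,l)$ is a list $x=\Gamma(k)\leq\dots\leq\Gamma(l)=y$. We view it as the up-right path which runs along line $i$ from $\Gamma(i-1)$ to $\Gamma(i)$ for $k<i\leq l$, and call $\Gamma(i)$ its position at level $i$. It has $l-k$ lines, width $y-x$ and slope $(y-x)/(l-k)$. The passage time is
\[
T(x,k;y,l)=\max_\Gamma\sum_{i=k+1}^{l}\bigl(W_i(\Gamma(i))-W_i(\Gamma(i-1))\bigr),
\]
and a maximiser is a geodesic. In the notation of \cite{Bha25a}, this is $T_{(x,k+1)}^{(y,l)}$. A bigeodesic is non-trivial if it is not a horizontal or vertical line. It is $\theta$-directed if it visits every line and $\Gamma(k)/k\to\theta$ as $k\to\pm\infty$.

Our dynamics are continuous centred Gaussian fields $W_k^t(x)$, indexed by $t\in\RR^d$, with $W_k^t(0)=0$ and
\begin{equation}\label{eq:cov}
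\EE\Bigl[\int f\,dW_k^s\int g\,dW_l^t\Bigr]=\ind_{k=l}\,\langle f,e^{-\rho(s,t)\sA}g\rangle,\qquad f,g\in L^2(\RR).
\end{equation}
There are two cases.
\begin{itemize}
\item \emph{The string dynamics}: $d=1$, $\sA=-\partial_x^2$ and $\rho(s,t)=|s-t|$. Up to an additive constant, each line solves $\partial_tW=\partial_x^2W+\sqrt2\,\eta$, with its own space-time white noise $\eta$. This is Funaki's random string \cite{Fun83}, a local, translation invariant, reversible Markov dynamics.
\item \emph{The Ornstein--Uhlenbeck (OU) dynamics} with $d\geq1$ parameters and Hurst index $H\in(0,1]$: here $\sA$ is the identity and $\rho(s,t)=|s-t|^{2H}$. The usual OU dynamics is the case $d=1$, $H=1/2$.
\end{itemize}
Each $W^t$ is a static BLPP environment, with passage times $T^t$. We study
\[
\scT=\{t\in\RR^d: W^t\text{ has a non-trivial bigeodesic}\}.
\]

\subsection{Main results 1: Exceptional times for the string dynamics}

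\begin{theorem}\label{thm:string}
For the string dynamics, almost surely $\scT\neq\emptyset$ and $\dim\scT=1/2$. Moreover, almost surely, for every interval $Q$ of positive length and all $0<\theta_1<\theta_2<\infty$, the set of $t\in Q$ at which there is a $\theta$-directed bigeodesic for some $\theta\in[\theta_1,\theta_2]$ has Hausdorff dimension $1/2$.
\end{theorem}

These times are indeed exceptional: $\scT$ is Lebesgue-null, so by stationarity a fixed time a.s.\ lies outside it. Conjecture 4 of \cite{Bha25b} predicts $\dim\scT=0$ for dynamical LPP, with resampling as the guiding example. Theorem \ref{thm:string} shows that the answer depends on the dynamics, even among local reversible ones.

\subsection{Main results 2: The threshold for Ornstein--Uhlenbeck dynamics}

\begin{theorem}\label{thm:ou}
For the OU dynamics with parameters $d$ and $H$, the following hold almost surely.
\begin{enumerate}
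\item If $d>2H$, then $\scT\neq\emptyset$ and $\dim\scT=d-2H$. As in Theorem \ref{thm:string}, the dimension is unchanged on restricting to any cube $Q$ and any interval of directions.
\item If $d=2H$, then $\dim\scT=0$, with the convention $\dim\emptyset=0$.
\item If $d<2H$, then $\scT=\emptyset$.
\end{enumerate}
\end{theorem}

So bigeodesics appear once the Hurst index of the usual OU dynamics is lowered by any amount, or once a second parameter is added. We do not decide here whether $\scT$ is empty when $d=2H$, or for rate-one resampling.

\paragraph{\textbf{Notational comments}} Set $(\gamma,\kappa)=(1/2,1/2)$ for the string dynamics and $(\gamma,\kappa)=(1,2H)$ for the OU dynamics. Then $\rho(s,t)^\gamma=|s-t|^\kappa$, and every interval $I$ satisfies
\begin{equation}\label{eq:kappa}
\langle\ind_I,(1-e^{-\rho(s,t)\sA})\ind_I\rangle\leq C(1+|I|)\,|s-t|^\kappa.
\end{equation}
For strings, the factor $1+|I|$ can be omitted. Both theorems identify the dimension as $d-\kappa$.

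Unless stated otherwise, $\theta$ lies in a fixed interval $\cI=[\theta_1,\theta_2]\subseteq(0,\infty)$. Constants may depend on $\cI$ and on the dynamics. The integer $m$ is a large scale, and $\Lambda$ denotes a power of $\log m$ whose exponent may increase from line to line. We write $\Lambda_0,\Lambda_1,\dots$ for such powers when they are held fixed. A number is \emph{negligible} if it is $O(m^{-A})$ for every $A$, uniformly in the other parameters. An event or a random variable is negligible if its probability or its $L^2$ norm is. Such terms are written $\negl$. The $L^2(\PP)$ norm is $\|\cdot\|$, and $\cF_m$ is generated by the lines $W_k=W_k^0$ with $-m<k\leq m$.

\section{Last passage percolation preliminaries}

\subsection{A uniform shape estimate}
Let $\Xi\geq1$ be the least number such that, for all integers $N\geq2$, all $t\in[0,1]^d$ and all $(x,k),(y,l)\in[-N,N]^2$ with $v=y-x\geq0$ and $n=l-k\geq1$,
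\begin{equation}\label{eq:shape}
|T^t(x,k;y,l)-2\sqrt{vn}|\leq\Xi\log N\,(\sqrt v\,n^{-1/6}+N^{-1}).
\end{equation}
When only one environment and a finite set of lines are in use, $\Xi$ denotes the smaller variable defined using only these.

\begin{lemma}\label{lem:shape}
We have $\PP(\Xi>u)\leq Ce^{-cu}$.
\end{lemma}
\begin{proof}
For fixed $t$ and fixed endpoints, $T^t$ is distributed as $\sqrt v$ times the top eigenvalue of an $n\times n$ GUE matrix \cite{OY02}. Hence $\PP(|T^t-2\sqrt{vn}|>u\sqrt v\,n^{-1/6})\leq Ce^{-cu}$ by \cite{LR10}; see also \cite[Section 2.1]{Bha25a}. Apply this with $\frac u2\log N$ in place of $u$, for $x,y,t$ in a grid of spacing $N^{-C_0}$. The failure probability is at most $N^{C-cu}$.

Moving $x,y,t$ to the grid changes a passage time by at most $CN$ times the modulus of continuity of the field at scale $N^{-C_0}$. If $C_0$ is large, then by \eqref{eq:kappa} and Gaussian chaining, this modulus exceeds $uN^{-10}$ with probability at most $N^{C-cu}$. Summing over $N$ proves the lemma.
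\end{proof}

For $\theta>0$, we centre the passage times and use sheared coordinates:
\[
U_{k,l}(x,y)=T(\theta k+x,k;\theta l+y,l)-2\sqrt\theta\,(l-k)-(y-x)/\sqrt\theta,
\]
with the value $-\infty$ if there is no staircase. The centring is additive along staircases. Put $n=l-k$, $v=\theta n+y-x$ and $\Pi=\theta^{-1/2}(\sqrt v-\sqrt{\theta n})^2$, so that $U+\Pi=T-2\sqrt{vn}$. Since $\sqrt v\leq\sqrt{\theta n}+\theta^{1/4}\sqrt\Pi$, the bound \eqref{eq:shape} gives
\begin{equation}\label{eq:pen}
|U_{k,l}(x,y)+\Pi|\leq\tfrac12\Pi+C(\Xi\log N)^2(\sqrt\theta\,n^{1/3}+N^{-1}),
\end{equation}
where $C$ does not depend on $\theta$. For $\theta\in\cI$, we have $\Pi\geq c\min\{(y-x)^2/n,|y-x|\}$.

\subsection{Transversal fluctuation estimates}

\begin{lemma}\label{lem:chord}
Suppose that a geodesic in $[-N,N]^2$ has $n$ lines, width at least $1/N$ and slope $\theta\in(0,\infty)$. If its portion between two levels has $n'\geq n/4$ lines and slope $\theta'$, then
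\[
|\sqrt{\theta'/\theta}-1|\leq C\,\Xi\,n^{-1/3}\log N,
\]
with $C$ independent of $\theta$.
\end{lemma}
\begin{proof}
The condition on the width gives $N^{-1}\leq C\sqrt\theta\,n^{1/3}$. Apply \eqref{eq:pen} to the whole geodesic, for which $\Pi=0$, and to the at most three pieces into which the two levels cut it. The value of $\Pi$ for the given portion is $\sqrt\theta\,n'(\sqrt{\theta'/\theta}-1)^2$, and we find that it is at most $C(\Xi\log N)^2\sqrt\theta\,n^{1/3}$.
\end{proof}

Call a staircase \emph{$\theta$-straight} if $|\Gamma(l)-\Gamma(k)-\theta(l-k)|\leq\Lambda|l-k|^{2/3}$ for all its levels $k,l$.

\begin{lemma}\label{lem:straight}
Given $\Lambda_0$, the following holds on $\{\Xi\leq\log^2m\}$. Every geodesic in $[-m^2,m^2]^2$ with $n$ lines and slope within $\Lambda_0n^{-1/3}$ of $\theta\in\cI$ is $\theta$-straight.
\end{lemma}
\begin{proof}
Let $\Lambda_1$ be a sufficiently large power. A portion with $n'\geq\Lambda_1$ lines can be reached from the whole geodesic through nested portions whose lengths decrease geometrically, by factors of at most $4$. Summing the errors in Lemma \ref{lem:chord}, all the slopes remain in $[\theta/2,2\theta]$, and the last one is within $\Lambda (n')^{-1/3}$ of $\theta$. Shorter portions have width at most $\Lambda$, by monotonicity.
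\end{proof}

\subsection{Directedness of bigeodesics}
Write $\theta_j(\Gamma)$ for the slope of the portion of $\Gamma$ between the levels $\pm2^j$. The next result is proved in Section \ref{sec:direct}.

\begin{proposition}\label{prop:direct}
The following hold almost surely, for all $t\in[0,1]^d$.
\begin{enumerate}
\item Every non-trivial bigeodesic $\Gamma$ of $W^t$ is $\theta$-directed for some $\theta\in(0,\infty)$, and $\theta_j(\Gamma)-\theta=O(j2^{-j/3})$.
\item Suppose that, along a sequence $J\to\infty$, we have $t_J\to t$ in $[0,1]^d$ and geodesics $\Gamma_J$ of $W^{t_J}$ between the levels $\pm2^J$. If $\Gamma_J(0)\in[0,1]$ and the slopes converge to $\theta\in(0,\infty)$, then $W^t$ has a $\theta$-directed bigeodesic.
\end{enumerate}
\end{proposition}

\subsection{Brownian boundary data}
Let $\phi,\psi$ be two-sided standard Brownian motions, independent of each other and of the lines. Define
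\[
\ff_{k,l}(y)=\sup_x\,[\phi(x)+U_{k,l}(x,y)],\qquad \fg_{k,l}(x)=\sup_y\,[U_{k,l}(x,y)+\psi(y)].
\]
Each statement about $\ff$ has a counterpart for $\fg$, obtained by a half-turn of the plane. The following lemma is known \cite{OY01,SS23,She23}; we recall its proof.

\begin{lemma}\label{lem:burke}
Up to an additive constant, $\ff_{k,l}$ is a standard Brownian motion. Further, let $0<\delta<\theta^{-1/2}$. There are coupled Brownian motions $\phi^\pm$ with drifts $\pm\delta$, independent of the lines, with the following property. The associated profiles $\ff^\pm_{k,l}$ are Brownian motions with drifts $\pm\delta$, and the increments of $\ff^+_{k,l}$ on $(-\infty,0]$ are independent of those of $\ff^-_{k,l}$ on $[0,\infty)$.
\end{lemma}
\begin{proof}
Let $A,B$ be independent Brownian motions with drifts $a>b$, and put $M(y)=\sup_{x\leq y}(A-B)(x)$. Burke's theorem \cite{OY01} states that, up to constants, $A^*=A-M$ and $B^*=B+M$ are independent Brownian motions with drifts $b$ and $a$. Write $A\star B=B^*$. Without the centring, $\ff$ is obtained from a Brownian motion with drift $\theta^{-1/2}$ by applying $\star W_i$ for each line. This gives the first claim.

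For $x\leq y$, we have
\[
\max_{[x,y]}(A-B-2M)=\max_{[x,y]}(A-B)-M(x)-M(y),
\]
as one checks separately when $M(y)=M(x)$ and when $M(y)>M(x)$. So the pairs of lines $(A,B)$ and $(A^*,B^*)$ have the same passage times, and $(Z\star A)\star B=(Z\star A^*)\star B^*$.

Take independent $A,Z$ with drifts $\theta^{-1/2}-\delta$ and $\theta^{-1/2}+\delta$, and use $(A,Z\star A)$ as uncentred boundary data. By the last identity and Burke's theorem, this pair has the same form after each line. Finally, the increments of $Z\star A$ to the left of a point depend only on those of $Z$ and $A$ to the left of it.
\end{proof}

Let $\Xi'\geq1$ be the least number such that, for all $N\geq2$ and $x,y\in[-N,N]$, both $|\phi(x)-\phi(y)|$ and $|\psi(x)-\psi(y)|$ are at most $\Xi'(1+|x-y|^{1/2})\log N$. For a given $N$, this bound fails with $u$ in place of $\Xi'$ with probability at most $N^{C-cu}$. Hence the event
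\[
\Reg=\{\Xi\leq\log^2m,\ \Xi'\leq\log^2m\}
\]
has negligible complement.

\begin{lemma}\label{lem:profile}
Let $m\geq2$, $-3m\leq k<l\leq3m$ and $n=l-k$. For $y\in\RR$, put $\ell=\Xi\,\Xi'\log(m+|y|)$. Then $|\ff_{k,l}(y)-\phi(y)|\leq C\ell^Cn^{1/3}$, and every maximiser $x$ satisfies $|x-y|\leq C\ell^Cn^{2/3}$.
\end{lemma}
\begin{proof}
Put $z=|x-y|$ and $\ell'=C\,\Xi\,\Xi'\log(m+|y|+z)$. By \eqref{eq:pen},
\[
\phi(x)+U_{k,l}(x,y)-\phi(y)\leq\ell'(1+\sqrt z)+\ell'^{\,2}n^{1/3}-c\min\{z^2/n,z\}.
\]
At $x=y$, the left side is at least $-C\ell^2n^{1/3}$. The right side falls below this once $z>C\ell^Cn^{2/3}$. For smaller $z$, it is at most $n^{1/3}$ times a polynomial in $\ell$.
\end{proof}

By Lemmas \ref{lem:straight} and \ref{lem:profile}, on $\Reg$ the staircases attaining $\ff_{k,l}(y)$ or $\fg_{k,l}(y)$ with $|y|\leq m$ are $\theta$-straight. We fix
\begin{equation}\label{eq:w}
w=m^{2/3}(\log m)^{C_1},
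\end{equation}
with $C_1$ so large that, on $\Reg$, the sheared position $\Gamma(i)-\theta i$ varies by at most $w/100$ along each of them.

We also use a classical barrier estimate \cite{Uch80}: a Brownian motion $B$ stays below $1+s^{1/4}$ on $[0,L]$ with probability at most $CL^{-1/2}$. By scaling, for all $u>0$,
\begin{equation}\label{eq:barrier}
\PP\bigl(B(s)\leq u+u^{1/2}s^{1/4}\text{ for all }s\in[0,L]\bigr)\leq CuL^{-1/2}.
\end{equation}

\subsection{Gaussian calculus}
See \cite{Nua06} for background. Let $P_\tau$ act on each Wiener chaos by applying $e^{-\tau\sA}$ to every variable of the kernel. Then, for $G\in L^2$,
\begin{equation}\label{eq:twotime}
\EE[G(W^s)G(W^t)]=\|P_{\rho(s,t)/2}G\|^2.
\end{equation}
The $P_\tau$ form a semigroup of self-adjoint, positivity preserving contractions. They commute with translations, and with conditioning on any set of lines.

Let $D_{x,k}G$ be the Malliavin derivative at the point $x$ of line $k$. We have $DP_\tau G=e^{-\tau\sA}P_\tau DG$ and
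\begin{equation}\label{eq:dirichlet}
-\frac{d}{d\tau}\Var(P_\tau G)=2\sum_k\EE\,\bigl\|\sA^{1/2}e^{-\tau\sA}P_\tau D_{\cdot,k}G\bigr\|_{L^2(\RR)}^2.
\end{equation}
Finally, let $G=\sum_JG_J$ be the orthogonal decomposition in which $G_J$ collects the chaos terms that use exactly the set $J$ of lines. Such terms have order at least $|J|$, so
\begin{equation}\label{eq:ES}
\sum_J|J|\,\|G_J\|^2\leq\sum_k\int\|D_{x,k}G\|^2dx.
\end{equation}

\section{Outline of the proofs}

\subsection{The first moment heuristic}
A geodesic with $n$ lines and a given direction meets a given unit interval in its bulk with probability about $n^{-2/3}$, and there are about $n^{1/3}$ distinguishable directions. By \eqref{eq:kappa}, moving the parameter by $h$ changes the weight of a staircase by about $(nh^\kappa)^{1/2}$. This reaches the fluctuation scale $n^{1/3}$ when $h^\kappa=n^{-1/3}$. So among $h^{-d}$ parameter cells, about $h^{\kappa-d}$ should see a long geodesic near the origin.

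For strings, $\kappa=1/2$ because a weight depends on point values of the lines, and these move by $h^{1/4}$. The resulting time scale is $n^{-2/3}$, the one at which the covering in \cite{Bha25a} is performed.

\subsection{A martingale which counts geodesics}
As in \cite{SS10,GPS10,Bha25b}, we use the second moment method. We build variables $Z_n\geq0$ with mean of order one, essentially supported on the event that a geodesic with $2n$ lines passes near the origin. The goal is a bound on $\|P_\tau Z_n\|^2$ which is uniform in $n$.

Because we use Brownian boundary data, $\EE[Z_n\mid\cF_m]$ is an object of the same kind at scale $m$. The martingale increments can therefore be estimated one scale at a time. Each of them is an integral over directions, and well-separated directions give almost orthogonal contributions. This reduces the problem to a single direction (Section \ref{sec:lower}).

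\subsection{Bounding the overlap}
For OU dynamics, Chatterjee's covariance identity \cite{Cha14} bounds the expected overlap $\cO(\tau)$ of geodesics at two times by about $m^{2/3}/\tau$. An identity of this kind drives \cite{Bha25b}. There are two obstacles to using it here.

First, the string dynamics has no spectral gap, and its covariance identity contains terms of both signs. Conservative dynamics are known to be difficult in percolation as well \cite{BGS13,GV19}. We observe that $W^0$ confines the jumps of the geodesics of $W^\tau$ to a set of density about $\sqrt\tau$. This rules out cancellation and gives $\cO(\tau)\leq\Lambda m^{2/3}\tau^{-1/2}$.

Second, such a bound only makes each dyadic scale contribute a polylogarithmic amount, and we need a summable series. We gain by showing that chaos terms involving few lines carry little variance. This step is inspired by the treatment of small spectral samples in \cite{GPS10}. A small set of lines has a member which is isolated at almost every scale, and such isolation is costly by the estimate of Section \ref{sec:annulus}.

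\subsection{The upper bound}
The estimate of Section \ref{sec:annulus} also applies to near-geodesics. We combine it with the stability of passage times at finitely many scales. Applying stability scale by scale is the strategy of \cite{Bha26a}.

\section{The cost of passing close to a point}\label{sec:annulus}

Fix $\Lambda_0$ and $\theta$. For integers $1\leq a<b\leq m$, let $\Near(a,b)$ be the event that there are numbers $z_l$ with $|z_l|\leq\Lambda_0|l|^{2/3}$, for $l\in\{\pm a,\pm b\}$, such that
\[
U_{-b,-a}(z_{-b},z_{-a})+U_{-a,a}(z_{-a},z_a)+U_{a,b}(z_a,z_b)\geq U_{-b,b}(z_{-b},z_b)-\Lambda_0a^{1/3}.
\]

\begin{proposition}\label{prop:annulus}
There is an event $E_{a,b}$, determined by the lines with indices in $(-b,-a]\cup(a,b]$ and by independent auxiliary randomness, such that $\Near(a,b)\setminus E_{a,b}$ is negligible and $\PP(E_{a,b})\leq\Lambda(a/b)^{2/3}$.
\end{proposition}

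The proof follows the comparison with two stationary profiles in \cite{BBS20}.

\begin{proof}
We may assume that $b/a$ exceeds any given power of $\log m$, since otherwise $E_{a,b}$ can be the whole space. Put $f(y)=U_{-b,-a}(z_{-b},y)$ and $g(y)=U_{a,b}(y,z_b)$. Let $\delta=\Lambda_1b^{-1/3}$, and let $f^\pm=\ff^\pm_{-b,-a}$ be as in Lemma \ref{lem:burke}.

Apply Lemma \ref{lem:profile} in the directions $(\theta^{-1/2}\pm\delta)^{-2}$. If $\Lambda_1$ is large, then off a negligible event, for every $|y|\leq b^{2/3}$, the maximisers for $f^+(y)$ exceed $\Lambda_0b^{2/3}$ and those for $f^-(y)$ are below $-\Lambda_0b^{2/3}$. By path crossing, $U(x,y')-U(x,y)$ is non-decreasing in $x$ when $y\leq y'$. Hence, for every allowed $z_{-b}$,
\begin{equation}\label{eq:sandwich}
f^-(y')-f^-(y)\leq f(y')-f(y)\leq f^+(y')-f^+(y),\qquad -b^{2/3}\leq y\leq y'\leq b^{2/3}.
\end{equation}
In the same way, the lines in $(a,b]$ give Brownian motions $g^\pm$ with drifts $\pm\delta$ which bound the increments of $g$. Again, the left increments of $g^+$ are independent of the right increments of $g^-$.

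Off a negligible event, \eqref{eq:sandwich} shows that $|f(z_{-a})-f(0)|$ and $|g(z_a)-g(0)|$ are at most $\Lambda a^{1/3}$. Also, \eqref{eq:pen} gives $U_{-a,a}(z_{-a},z_a)\leq\Lambda a^{1/3}$, and $U_{-a,a}(y,y)\geq-\Lambda a^{1/3}$ for $|y|\leq b^{2/3}$. Since $U_{-b,b}(z_{-b},z_b)\geq f(y)+U_{-a,a}(y,y)+g(y)$, the event $\Near(a,b)$ now implies
\[
(f+g)(y)-(f+g)(0)\leq\Lambda_2a^{1/3}\quad\text{for }|y|\leq b^{2/3}.
\]
By \eqref{eq:sandwich}, the same bound holds for $f^-+g^-$ on $[0,b^{2/3}]$ and for $f^++g^+$ on $[-b^{2/3},0]$. Let $E_{a,b}$ be the intersection of these two independent events. Each asks a Brownian motion with variance $2$ and drift $-2\delta$ to stay below $\Lambda_2a^{1/3}$ for time $b^{2/3}$. Its probability is at most $C\Lambda_2a^{1/3}(b^{-1/3}+\delta)$.
\end{proof}

\section{The overlap of geodesics at two times}\label{sec:overlap}

Consider the routed profile $S=\ff_{-m,0}+\fg_{0,m}$, and define
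\[
A_L=\Bigl\{\max_{[0,1]}S=\max_{[-L,L]}S\Bigr\},\qquad Y=Y_m^\theta=\PP(A_w\mid\cF_m),\qquad K=\exp\bigl((\log m)^{1/3}\bigr).
\]
This section proves the following estimate, in which the power of $K$ beats $\Lambda$.

\begin{proposition}\label{prop:overlap}
For $\varepsilon\in(0,1)$ and $\tau\in(0,1]$, we have $\|P_\tau Y\|^2\leq\Lambda K^{-\varepsilon/4}m^{-1}\tau^{-\gamma-\varepsilon}$.
\end{proposition}

\subsection{Reduction to a passage time}
Let
\[
F^*=\max_{|x|\leq w/4}\,[\phi(x)+\fg_{-3m,3m}(x)],\qquad F=\EE[F^*\mid\cF_{2m}],\qquad V(\tau)=\Var(P_\tau F).
\]
Thus $F^*$ is the maximum of a Gaussian process indexed by staircases between the levels $\pm3m$. Its maximiser $\Gamma$ is a.s.\ unique, and is $\theta$-straight on $\Reg$. By Lemma \ref{lem:profile}, the width of $\Gamma$ has polynomially bounded moments and $\Var F\leq\Lambda m^{2/3}$. The formula for the derivative of a maximum gives
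\begin{equation}\label{eq:DF}
D_{x,k}F=\PP\bigl(\Gamma(k-1)\leq x\leq\Gamma(k)\mid\cF_{2m}\bigr),\qquad -2m<k\leq2m.
\end{equation}
For $j\in\ZZ$ and $|k|\leq2m$, put $I_{j,k}=[\theta k+j,\theta k+j+1)$ and
\[
Y_{j,k}=\PP(\Gamma(k)\in I_{j,k}\mid\cF_{2m}),\qquad \cO(\tau)=\sum_{j,k}\|P_\tau Y_{j,k}\|^2.
\]
The function $\cO$ is non-increasing. Each level $k$ contributes at most $1$ to it, and the terms with $|j|>w$ have a negligible sum.

\begin{lemma}\label{lem:link}
We have $m^{5/3}\|P_\tau Y\|^2\leq C\cO(\tau)+\negl$.
\end{lemma}
\begin{proof}
Let $|k|\leq m$ and $|j|\leq w/8$. Let $A_{j,k}$ be the event that $\ff_{-3m,k}+\fg_{k,3m}$ attains its maximum over $[j-w,j+w]$ in $[j,j+1)$. On $A_{j,k}\cap\Reg$, the staircase attaining this maximum starts at a sheared position in $[-w/4,w/4]$, so it competes for $F^*$. Conversely, $\Gamma(k)-\theta k\in[j-w,j+w]$. Hence the two staircases a.s.\ coincide, and $\Gamma(k)\in I_{j,k}$.

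By Lemma \ref{lem:burke}, the conditional probability of $A_{j,k}$ given the lines in $(k-m,k+m]$ is a translate of $Y$. Conditioning on these lines is a contraction which commutes with $P_\tau$. So $\|P_\tau Y_{j,k}\|\geq\|P_\tau Y\|-\negl$. Now sum over $j$ and $k$.
\end{proof}

Put $\tau_0=K^{-1/4}$. The next two lemmas are the main inputs.

\begin{lemma}\label{lem:rough}
For $m^{-1}\leq\tau\leq\tau_0$, we have $\cO(\tau)\leq\Lambda\tau^{1-\gamma}|V'(\tau)|+\Lambda$.
\end{lemma}

\begin{lemma}\label{lem:spectral}
We have $\sum_{0<|J|\leq K}\|F_J\|^2\leq m^{1/3+o(1)}$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:overlap} assuming Lemmas \ref{lem:rough} and \ref{lem:spectral}]
By the spectral theorem, $V$ is a positive mixture of the functions $e^{-2\sigma\tau}$ with $\sigma\geq0$. Hence $|V'(\tau)|\leq\tau^{-1}V(\tau/2)$, and Lemma \ref{lem:rough} gives
\begin{equation}\label{eq:first}
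\cO(\tau)\leq\Lambda\tau^{-\gamma}V(\tau/2)+\Lambda\leq\Lambda\tau^{-\gamma}m^{2/3},\qquad m^{-1}\leq\tau\leq\tau_0.
\end{equation}
The final bound also holds for $\tau<m^{-1}$, since $\cO(\tau)\leq4m+1$.

On $\Reg$, every horizontal segment of $\Gamma$ has length at most $\Lambda$. So \eqref{eq:DF} implies that $\sum_k\int\|P_\tau D_{x,k}F\|^2dx\leq\Lambda\cO(\tau)+\negl$. Use Lemma \ref{lem:spectral} for the sets with $|J|\leq K$, and \eqref{eq:ES} with $G=P_\tau F$ for the others. This yields
\[
V(\tau)\leq m^{1/2}+\Lambda K^{-1}\cO(\tau).
\]
By \eqref{eq:first}, we get $V(\tau_0/2)\leq\Lambda K^{-3/4}m^{2/3}$, and then $\cO(\tau_0)\leq\Lambda K^{-1/2}m^{2/3}$.

For $\tau\geq\tau_0$, use this bound and the monotonicity of $\cO$. For $\tau\leq\tau_0$, use \eqref{eq:first} and $\tau^\varepsilon\leq K^{-\varepsilon/4}$. In both cases, $\cO(\tau)\leq\Lambda K^{-\varepsilon/4}m^{2/3}\tau^{-\gamma-\varepsilon}$. Lemma \ref{lem:link} finishes the proof.
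\end{proof}

\subsection{The proof of Lemma \ref{lem:rough}}
Choose an integer $r$ with $\log m\leq r\leq\Lambda$ such that, on $\Reg$, the staircase $\Gamma$ advances by at least $2$ over any $r$ consecutive lines. Call a level $k$ interior if $|k|\leq2m-r$. The other levels contribute at most $2r$ to $\cO(\tau)$. So we need only consider interior $k$ and $|j|\leq w$.

\begin{proof}[Proof for the OU dynamics]
By the choice of $r$ and \eqref{eq:DF},
\[
Y_{j,k}\leq\sum_{l=k+1}^{k+r}\int_{\theta k+j}^{\theta k+j+2}D_{x,l}F\,dx+\negl.
\]
Apply $P_\tau$ and the Cauchy--Schwarz inequality, sum over $j,k$, and compare with \eqref{eq:dirichlet}.
\end{proof}

\begin{proof}[Proof for the string dynamics]
Let $\Gamma^\tau$ be the maximiser for $(W^\tau,\phi,\psi)$, and let $p_\tau$ be the kernel of $e^{\tau\partial_x^2}$. Define
\[
\nu_k(x)=\EE[p_\tau(x-\Gamma^\tau(k))\mid\cF_{2m}],
\]
so that $0\leq\nu_k\leq m$. By \eqref{eq:dirichlet} and \eqref{eq:DF},
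\begin{equation}\label{eq:nu}
|V'(\tau)|=2\sum_{k=-2m+1}^{2m}\EE\int(\nu_k(x)-\nu_{k-1}(x))^2dx.
\end{equation}

\emph{Step 1: possible jump locations.} Put $\alpha=4r\tau^{1/4}\log m$. For $u\in\RR$ and $1\leq i,i'\leq r$, consider the local profile
\begin{equation}\label{eq:local}
y\mapsto T(u-1,k-i;y,k)+T(y,k;u+2,k+i'),\qquad y\in[u,u+1].
\end{equation}
Let $\cN_k$ be the set of $y$ such that, for every $u\in[y-1,y]$, one of these $r^2$ profiles is within $\alpha$ of its maximum at $y$. Let $\cN_k^+$ be the neighbourhood of $\cN_k$ of radius $\sqrt\tau\log m$. These random sets are stationary under horizontal translations. They depend only on the lines in $(k-r,k+r]$, and so are $\cF_{2m}$-measurable for interior $k$.

We claim that $\Gamma^\tau(k)\in\cN_k$ off a negligible event. Suppose that $\Reg$ holds for $W^\tau$ and that $\Gamma^\tau(k)\in[u,u+1]$. Then $\Gamma^\tau$ passes through the positions $u-1$ and $u+2$ within $r$ lines of level $k$. So $\Gamma^\tau(k)$ maximises one of the profiles \eqref{eq:local} computed from $W^\tau$.

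An increment of $W_l^\tau-W_l^0$ over an interval $I$ has variance at most $C\min\{|I|,\sqrt\tau\}$. By Gaussian chaining, off a negligible event, this function oscillates by at most $\tau^{1/4}\log m$ on every interval of length $3$ in $[-m^2,m^2]$, for all $|l|\leq3m$. Each relevant profile then changes by at most $\alpha/2$ between the two times, which proves the claim. With the Gaussian tail of $p_\tau$, it gives
\begin{equation}\label{eq:outside}
\EE\int_{\RR\setminus\cN_k^+}\nu_k(x)\,dx=\negl\qquad\text{for interior }k.
\end{equation}

\emph{Step 2: these locations are sparse.} By Lemma \ref{lem:nearmax} with $q=r^4$, off a negligible event, the part of $\cN_k$ in a given unit interval is covered by $r^6$ intervals of length $\alpha^2$. Hence, for each fixed interval $I$ of length $3$,
\begin{equation}\label{eq:sparse}
\mathrm{Leb}(\cN_k^+\cap I)\leq\Lambda\sqrt\tau\quad\text{off a negligible event}.
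\end{equation}
Take $I$ concentric with $I_{j,k}$. Since $\tau$ is small, $P_\tau Y_{j,k}\leq2\int_I\nu_k$. By \eqref{eq:outside}, \eqref{eq:sparse} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:atomic}
\|P_\tau Y_{j,k}\|^2\leq\Lambda\sqrt\tau\;\EE\int_I\nu_k^2+\negl.
\end{equation}

\emph{Step 3: no cancellation.} By \eqref{eq:sparse}, stationarity and $\tau\leq\tau_0$, we have $\PP(x\in\cN_k^+)\leq1/2$ for every $x$. For an interior $k$, choose $\lceil\log^2m\rceil$ interior levels $k'$ which are $2r$ apart and lie within $\Lambda_1=4r\log^2m$ of $k$. The events $\{x\in\cN_{k'}^+\}$ are independent, so their intersection is negligible. Outside it, telescoping from $k$ to a level $k'$ with $x\notin\cN^+_{k'}$ gives
\[
\nu_k(x)\leq\sum_l|\nu_l(x)-\nu_{l-1}(x)|+\sum_{k'}\nu_{k'}(x)\,\ind(x\notin\cN_{k'}^+),
\]
where $l\in(-2m,2m]$ and $|l-k|\leq\Lambda_1$. Square this, integrate over $|x-\theta k|\leq2w$, and sum over the interior $k$. By \eqref{eq:nu} and \eqref{eq:outside},
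\[
\sum_k\EE\int_{|x-\theta k|\leq2w}\nu_k^2\leq\Lambda|V'(\tau)|+\negl.
\]
Together with \eqref{eq:atomic}, this proves the lemma.
\end{proof}

\subsection{The proof of Lemma \ref{lem:spectral}}

\begin{proof}
Let $q=\lfloor\log_2K\rfloor$. A \emph{pattern} is a union $\cD$ of at most $q$ intervals of the form $[z/(2K),z]$, where $z\in[1,8m]$ is a power of two. There are $m^{o(1)}$ patterns.

We claim that every $J\subseteq(-2m,2m]$ with $0<|J|\leq K$ has an element $k$ whose distances to the other elements all lie in one pattern. To see this, split $J$ at its largest gap, keep the part with fewer elements, and repeat. After at most $q$ steps, one element $k$ remains. If the current set at some step has diameter $z$, then the elements discarded at that step are at distance between $z/K$ and $z$ from $k$. Rounding $z$ up to a power of two proves the claim.

Fix $k$ and $\cD$. Let $\mathcal J$ consist of $k$ and of the $l\in(-2m,2m]$ with $|l-k|\in\cD$. The Gaussian Poincar\'e inequality on line $k$ gives
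\begin{equation}\label{eq:poincare}
\sum_{J:\,k\in J\subseteq\mathcal J}\|F_J\|^2\leq\int\bigl\|\EE[D_{x,k}F\mid W_l,\ l\in\mathcal J]\bigr\|^2dx.
\end{equation}
Take two copies of $(W,\phi,\psi)$ which share the lines in $\mathcal J$ and are otherwise independent. By \eqref{eq:DF}, the integrand is the probability that both maximisers pass through the point $x$ of line $k$. The integral over $|x-\theta k|>w$ is negligible.

The set $[1,m]\setminus\cD$ is a union of at most $q+1$ intervals, and the product of their endpoint ratios is at least $m(2K)^{-q}$. So it contains at most $q+1$ disjoint intervals $[a_i,b_i]$ with integer endpoints $a_i<b_i$ and
\[
\prod_i(b_i/a_i)\geq m(8K)^{-q-1}=m^{1-o(1)}.
\]
Suppose that a maximiser is $\theta$-straight and passes through $x$ on line $k$. Then, for a suitable $\Lambda_0$, all the events $\Near(a_i,b_i)$ hold in its environment, recentred at $(x,k)$. The corresponding events $E_{a_i,b_i}$ of Proposition \ref{prop:annulus} use disjoint sets of lines, none of them in $\mathcal J$. With fresh auxiliary randomness for each, they are independent across $i$ and across the two copies. Hence the integrand in \eqref{eq:poincare} is at most
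\[
\prod_i\Lambda^2(a_i/b_i)^{4/3}+\negl\leq m^{-4/3+o(1)}.
\]
Integrating over $|x-\theta k|\leq w$ and summing over $k$ and $\cD$ gives $m^{1/3+o(1)}$.
\end{proof}

\section{Existence of exceptional times and lower bounds on their dimension}\label{sec:lower}

For $L\geq m$, define
\[
X^\theta_{m,L}=L\,\PP(A_L\mid\cF_m),\qquad Z_{m,L}=\int_{\cI}X_{m,L}^\theta\,d\theta.
\]
By Lemma \ref{lem:burke}, $S$ is a Brownian motion of variance $2$. So the arcsine law gives $\EE X_{m,L}^\theta\geq1/\pi$. For $m'>m$, the profiles $\ff_{-m',-m}$ and $\fg_{m,m'}$ can serve as boundary data at the levels $\pm m$. Hence the same lemma gives
\begin{equation}\label{eq:mart}
\EE[X_{m',L}^\theta\mid\cF_m]=X_{m,L}^\theta.
\end{equation}
From now on, $n$ is a power of two and $Z_n=Z_{n,n}$. The main estimate of the paper is the following.

\begin{proposition}\label{prop:second}
For every $\varepsilon\in(0,1)$, there is $C_\varepsilon$ such that $\|P_\tau Z_n\|^2\leq C_\varepsilon\tau^{-\gamma-\varepsilon}$ for all $n\geq2$ and $\tau\in(0,1]$.
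\end{proposition}

\subsection{Approximation by functions of a tube}
Let $\mathcal T_x^\theta=\{(y,k):-m<k\leq m,\ |y-\theta k|\leq2x\}$. The errors in the next lemma are uniform in $L$, which may be arbitrarily large compared with $m$.

\begin{lemma}\label{lem:tube}
Let $L\geq m$ and $16w\leq x\leq m$. There is a random variable $X^{(x)}$, determined by the Brownian increments in $\mathcal T_x^\theta$, such that
\[
X_{m,L}^\theta\leq\Lambda m^{2/3}Y+\negl,\qquad |X_{m,L}^\theta-X^{(x)}|\leq\Lambda m\,x^{-1/2}\,Y+\negl.
\]
Also, $\sup_{\theta\in\cI,\,L\geq m}\|X^\theta_{m,L}\|<\infty$ for every fixed $m\geq2$.
\end{lemma}
\begin{proof}
\emph{Step 1: a surrogate for $A_L$.} For $2w\leq x\leq m$, define $S^{(x)}$ as $S$ was defined, but using only staircases whose sheared positions stay in $[-x,x]$. Let $A^{(x)}$ be the event $A_{x/2}$ for $S^{(x)}$. It depends only on $\mathcal T_x^\theta$ and on $\phi,\psi$ in $[-x,x]$. By the choice of $w$ in \eqref{eq:w}, it agrees with $A_{x/2}$ on $\Reg$. Put $R=\phi+\psi$ and
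\[
B_x=A^{(x)}\cap\{R(y)\leq0\text{ for }x/2\leq|y|\leq L\},\qquad X^{(x)}=L\,\PP(B_x\mid\cF_m).
\]
By Lemma \ref{lem:profile}, on $\Reg$ we have, for all $y$,
\[
\bigl|S(y)-\max_{[0,1]}S-R(y)\bigr|\leq\beta(y):=m^{1/3}\log^C(m+|y|).
\]
Define the events
\begin{align*}
\Below&=\{R(y)\leq\beta(y)\text{ whenever }2w\leq|y|\leq L\},\\
\Return&=\{R(y)\geq-\beta(y)\text{ for some }y\text{ with }x/2\leq|y|\leq L\}.
\end{align*}
Then, on $\Reg$,
\begin{equation}\label{eq:incl}
A_L\cup B_x\subseteq A^{(2w)}\cap\Below,\qquad A_L\,\triangle\,B_x\subseteq A^{(2w)}\cap\Below\cap\Return.
\end{equation}
Indeed, if $\Return$ fails, then both $A_L$ and $B_x$ reduce to $A^{(x)}$.

\emph{Step 2: barrier probabilities.} We have $\beta(y_0+s)\leq C(\beta(y_0)+\beta(y_0)^{1/2}s^{1/4})$ for $y_0,s\geq0$. So \eqref{eq:barrier} gives, for $u\geq0$ and $y_1\geq2y_0$,
\begin{equation}\label{eq:survive}
\PP\bigl(R(y)-R(y_0)\leq u+\beta(y)\text{ for all }y\in[y_0,y_1]\bigr)\leq C(u+\beta(y_0))\,y_1^{-1/2}.
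\end{equation}
Condition on $\cF_m$ and on $\phi,\psi$ in $[-2w,2w]$. This determines $A^{(2w)}$. Suppose that $|R(\pm2w)|\leq\Lambda m^{1/3}$, as is the case on $\Reg$. The two sides of $\Below$ are conditionally independent, and each has probability at most $\Lambda m^{1/3}L^{-1/2}$.

Suppose that $\Return$ occurs as well, say at a point of $[z,z']$, where $z=2^ix/2$ and $z'=\min\{2z,L\}$. With $M=\max_{[z,z']}R$, the following three conditions hold.
\begin{enumerate}
\item $R\leq\beta$ on $[2w,z/2]$. By \eqref{eq:survive}, this has probability at most $\Lambda m^{1/3}z^{-1/2}$.
\item $R(y)-R(z')\leq\beta(y)+\beta(2z)+M-R(z')$ for $y\in[z',L]$. This depends only on the increments after $z$. Its probability is at most $C(\beta(2z)+\sqrt z)L^{-1/2}\leq\Lambda\sqrt{z/L}$. Here we use \eqref{eq:survive} if $L\geq4z$, and the bound is trivial otherwise.
\item $|M|\leq\beta(2z)$. Given all increments outside $[z/2,z]$, this has probability at most $C\beta(2z)z^{-1/2}$.
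\end{enumerate}
The product of these bounds, summed over $i\geq0$, is at most $\Lambda m^{2/3}(xL)^{-1/2}$. Including the other side, the conditional probabilities of $\Below$ and $\Below\cap\Return$ are at most $\Lambda m^{2/3}/L$ and $\Lambda m\,x^{-1/2}/L$ respectively. Also, $\PP(A^{(2w)}\mid\cF_m)\leq Y+\negl$. By \eqref{eq:incl}, the contribution of $\Reg$ satisfies both claimed bounds.

\emph{Step 3: the complement of $\Reg$.} For $\Theta\geq1$, let $\mathcal H(\Theta)$ be the event that $R(y)\leq\Theta(1+|y|^{1/4})$ for all $|y|\leq L$. By \eqref{eq:barrier}, its conditional probability given $\phi,\psi$ on $[-N,N]$ is at most
\[
C\bigl(\Theta^2N+|R(N)|+|R(-N)|\bigr)^2/L.
\]
The event $\{\Xi'>u\}$ is a union over $N$ of events which depend only on $[-N,N]$ and have probability at most $N^{C-cu}$. The Cauchy--Schwarz inequality and a sum over $N$ therefore give
\[
\PP(\mathcal H(\Theta),\ \Xi'\geq u)\leq C\Theta^4e^{-cu}/L
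\]
for large $u$. For bounded $u$, this follows directly from \eqref{eq:barrier}.

By Lemma \ref{lem:profile} and the definition of $\Xi'$, the event $A_L\cup B_x$ implies $\mathcal H(C(m\,\Xi\,\Xi')^C)$. Here $\Xi$ is $\cF_m$-measurable. So, for $i\geq0$,
\[
L\,\PP\bigl(A_L\cup B_x,\ 2^i\leq\Xi'<2^{i+1}\mid\cF_m\bigr)\leq C(m\,\Xi\,2^i)^Ce^{-c2^i}.
\]
Off $\Reg$, either $\Xi>\log^2m$ or $2^{i+1}>\log^2m$. Summing over $i$ and using Lemma \ref{lem:shape} shows that this part is negligible. The displayed bound for $A_L$ alone holds for every $m\geq2$, and its sum over all $i$ gives the last assertion.
\end{proof}

\subsection{The proof of Proposition \ref{prop:second}}

\begin{proof}
Let $m\leq n$ be a large power of two, and take $L=n$. Put $x_i=2^i\cdot16w$, and let $I$ be the largest index with $x_I\leq m$. Write $X_{m,n}^\theta=\sum_{i=0}^{I+1}G_i^\theta$, where
\[
G_0^\theta=X^{(x_0)},\qquad G_i^\theta=X^{(x_i)}-X^{(x_{i-1})}\quad(1\leq i\leq I),\qquad G_{I+1}^\theta=X_{m,n}^\theta-X^{(x_I)}.
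\]
By Lemma \ref{lem:tube}, $|G_i^\theta|\leq\Lambda m\,x_i^{-1/2}Y_m^\theta+\negl$. Let $\widetilde G_i^\theta=G_i^\theta-\EE[G_i^\theta\mid\cF_{m/2}]$. Since $P_\tau$ commutes with this conditioning and preserves positivity, Proposition \ref{prop:overlap} gives
\begin{equation}\label{eq:Gi}
\|P_\tau\widetilde G_i^\theta\|^2\leq\bigl\|P_\tau|G_i^\theta|\bigr\|^2\leq\Lambda K^{-\varepsilon/4}\,\frac{m}{x_i}\,\tau^{-\gamma-\varepsilon}.
\end{equation}

Now let $i\leq I$ and $|\theta-\theta'|\geq10x_i/m$. On the lines with $|k|\geq m/2$, the tubes $\mathcal T_{x_i}^\theta$ and $\mathcal T_{x_i}^{\theta'}$ are at distance at least $x_i$. The chaos kernels of $\widetilde G_i^\theta$ are supported on tuples of points of its tube, at least one of which lies on such a line. The same is true for $\theta'$.

Split the kernels according to the lines of their variables. This splitting is orthogonal and is preserved by $P_\tau$. In each part, at least one variable must be carried between two sets at distance $x_i$, and $e^{-2\tau\sA}$ has norm at most $Ce^{-cx_i^2}$ between such sets. Thus
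\[
\bigl|\EE[P_\tau\widetilde G_i^\theta\,P_\tau\widetilde G_i^{\theta'}]\bigr|\leq Ce^{-cx_i^2}\,\|G_i^\theta\|\,\|G_i^{\theta'}\|=\negl.
\]
The remaining pairs $(\theta,\theta')\in\cI^2$ have measure at most $Cx_i/m$. For $i=I+1$, this is true of all pairs, since $x_{I+1}>m$. So \eqref{eq:mart} and \eqref{eq:Gi} give
\[
\|P_\tau(Z_{m,n}-Z_{m/2,n})\|^2=\Bigl\|\sum_{i=0}^{I+1}\int_\cI P_\tau\widetilde G_i^\theta\,d\theta\Bigr\|^2\leq\Lambda K^{-\varepsilon/4}\tau^{-\gamma-\varepsilon}.
\]
These increments are orthogonal for different $m$. For $m=2^j$, the factor $\Lambda K^{-\varepsilon/4}$ is at most $Cj^Ce^{-c\varepsilon j^{1/3}}$, which is summable. The initial term $\|Z_{m_0,n}\|$ is bounded uniformly in $n$, by the last assertion of Lemma \ref{lem:tube}.
\end{proof}

\subsection{The lower bounds in Theorems \ref{thm:string} and \ref{thm:ou}}

\begin{proof}
Assume that $d>\kappa$. By stationarity and a countable union, it suffices to treat a fixed $\cI$, a fixed closed cube $Q\subseteq[0,1]^d$ of diameter at most $1$, and a fixed $\sigma\in(0,d-\kappa)$.

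Let $\mathcal K_n$ be the set of $t\in Q$ for which $W^t$ has a geodesic $\Gamma$ between the levels $\pm n$, with $\Gamma(0)\in[0,1]$ and slope within $n^{-1/4}$ of $\cI$. Take $m=L=n$ and work on $A_n\cap\Reg$. Consider the staircase attaining $\max_{[0,1]}S$. A geodesic with the same endpoints is $\theta$-straight, so it crosses level $0$ in $[-n,n]$. By the definition of $A_n$, the staircase is therefore itself a geodesic. Consequently,
\[
\EE[Z_n(W^t);\,t\notin\mathcal K_n]\leq Cn\,\PP(\Reg^c)\to0.
\]

Let $\mu_n(dt)=Z_n(W^t)\ind_{\mathcal K_n}(t)\,dt$. Then $\EE\mu_n(Q)\geq c$ for large $n$. By \eqref{eq:twotime} and Proposition \ref{prop:second} with $\varepsilon$ small,
\[
\sup_n\EE\iint\frac{\mu_n(ds)\mu_n(dt)}{|s-t|^\sigma}\leq C\iint_{Q\times Q}|s-t|^{-\sigma-\kappa(1+\varepsilon/\gamma)}\,ds\,dt<\infty.
\]
In particular, $\EE\mu_n(Q)^2$ is bounded. By the Paley--Zygmund and Markov inequalities, with probability bounded away from zero, $\mu_n$ has mass at least $c'$ and $\sigma$-energy at most $C'$. So the event $\mathcal E$ that this happens for infinitely many $n$ has positive probability.

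On $\mathcal E$, a weak limit along these $n$ is a non-zero measure of finite $\sigma$-energy. Its support has dimension at least $\sigma$. Each point of the support is a limit of points of the sets $\mathcal K_n$. By Proposition \ref{prop:direct}(2), it admits a bigeodesic with direction in $\cI$.

Finally, the lines are i.i.d., so almost surely some vertical translate of the field lies in $\mathcal E$. Such a translation affects neither the existence nor the direction of a bigeodesic. Hence the lower bound $\sigma$ holds almost surely.
\end{proof}

\section{Upper bounds on the Hausdorff dimension of exceptional times}

In this section, $m=n$ is a large power of two and $h=n^{-1/(3\kappa)}$. We first record a stability estimate; compare the rotation argument in \cite{Bha26a}.

\begin{lemma}\label{lem:stable}
Off a negligible event, the following holds for all $s,t\in[0,1]^d$ with $|s-t|\leq h$ and all endpoints in $[-n^2,n^2]^2$:
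\[
|T^s(x,k;y,l)-T^t(x,k;y,l)|\leq\Lambda\,(y-x+l-k)^{1/2}\,n^{-1/6}.
\]
\end{lemma}
\begin{proof}
Fix $s,t$ and the endpoints. The fields $W^s+W^t$ and $W^s-W^t$ are independent. Given the first, $T^s$ and $T^t$ have the same law. Each is then the maximum of a Gaussian process whose variances are at most $C(y-x+l-k)h^\kappa$, by \eqref{eq:kappa}. Gaussian concentration around the common conditional mean gives the bound off a negligible event. A polynomially fine grid extends it to all $s,t$ and endpoints, as in Lemma \ref{lem:shape}.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorems \ref{thm:string} and \ref{thm:ou}]
By Proposition \ref{prop:direct}(1), translation invariance and a countable union, it suffices to consider the set $\scT'$ of $t\in[0,1]^d$ which admit a bigeodesic $\Gamma$ with $\Gamma(0)\in[0,1]$ and direction in $\cI$.

Fix an integer $I$, and put $a_i=\lceil n^{1-(2/3)^i}\rceil$ for $0\leq i\leq I$. Then $a_0=1$ and $a_{i+1}^{1/2}n^{-1/6}\leq2a_i^{1/3}$. Partition $[0,1]^d$ into $O(h^{-d})$ cubes of diameter at most $h$. Choose an $n^{-1/3}$-dense set of $O(n^{1/3})$ directions in $\cI$. Mark a cube if, at its centre and for one of these directions, all the events $\Near(a_i,a_{i+1})$ with $i<I$ occur.

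The events $E_{a_i,a_{i+1}}$ use disjoint lines. So, by Proposition \ref{prop:annulus}, the expected number of marked cubes is at most
\[
\Lambda^Ih^{-d}n^{1/3}a_I^{-2/3}\leq h^{\kappa-d-3\kappa(2/3)^I}
\]
for large $n$.

Let $t\in\scT'$. By Proposition \ref{prop:direct}(1) and Lemma \ref{lem:straight}, for all large $n$, the portion of $\Gamma$ between the levels $\pm n$ is $\theta$-straight for one of the chosen directions. At time $t$, its sheared positions satisfy the inequality defining $\Near(a_i,a_{i+1})$ with no deficit. By the Borel--Cantelli lemma, the conclusion of Lemma \ref{lem:stable} holds for all large $n$. So passing to the centre of the cube changes each of the four passage times by at most $\Lambda a_i^{1/3}$. Hence, if $\Lambda_0$ is large enough, $t$ lies in a marked cube for all large $n$.

Summing over dyadic $n$ shows that $\scT'$ a.s.\ has zero $\sigma$-dimensional Hausdorff measure whenever $\sigma>0$ and $\sigma>d-\kappa+3\kappa(2/3)^I$. Letting $I\to\infty$ gives $\dim\scT\leq\max\{d-\kappa,0\}$. If $d<\kappa$ and $I$ is large, the expected numbers of marked cubes are summable, so $\scT=\emptyset$.
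\end{proof}

\section{Appendix 1: Directedness of bigeodesics}\label{sec:direct}

We prove Proposition \ref{prop:direct}. The argument goes back to Newman \cite{New95}. Axial directions are excluded in the spirit of \cite[Section 5]{BHS22} and \cite[Appendix 1]{Bha25a}.

\begin{proof}
Fix $M\geq1$ and put $\varepsilon_j=C\,\Xi\,j2^{-j/3}$. By Lemma \ref{lem:chord}, there is $j_0=j_0(\Xi,M)$ such that every geodesic with $|\Gamma(0)|\leq M$ satisfies
\begin{equation}\label{eq:step}
|\theta_j/\theta_{j+1}-1|\leq\varepsilon_j\qquad\text{if }j\geq j_0\text{ and }4^{-j}\leq\theta_{j+1}\leq M.
\end{equation}
Let $\Gamma$ be a non-trivial bigeodesic of $W^t$, with $t\in[0,1]^d$.

\emph{Step 1: $\Gamma$ visits every line.} Otherwise, one of its ends is a horizontal ray attached to a jump. By optimality, a difference $B^t$ of two adjacent lines is then bounded above on a half-line. We show that a.s.\ this fails for all $t$.

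For strings, \eqref{eq:kappa} and Gaussian chaining give $\sup_{t\in[0,1]}|B^t(y)-B^0(y)|=O(\log|y|)$ along the integers. The law of the iterated logarithm for $B^0$ then suffices. For the OU dynamics, the law of $t\mapsto|y|^{-1/2}B^t(y)$ does not depend on $y$. So, for a small enough cube $Q$, the event $\{\limsup|y|^{-1/2}\inf_{t\in Q}B^t(y)\geq1\}$ has positive probability, on either half-line. The increments in $y$ are independent, so Kolmogorov's zero-one law gives it probability one.

\emph{Step 2: $\theta_j(\Gamma)$ is bounded.} For an integer $\lambda\geq1$, consider the field $\lambda^{-1/2}W_k^{\lambda^2t}(\lambda x)$ for strings, or $\lambda^{-1/2}W_k^t(\lambda x)$ for the OU dynamics. It has the law of $W$, and its unit parameter cube covers the original one. Let $\Xi_\lambda$ be its variable from \eqref{eq:shape}. By Fatou's lemma, a.s.\ there is $u$ with $\Xi_\lambda\leq u$ for infinitely many $\lambda$.

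Choose $j_1$ large in terms of $u$. Then choose such a $\lambda$ with $|\Gamma(0)|\leq\lambda$ and $\theta_{j_1}\leq\lambda/2$. The rescaled bigeodesic has slopes $\tilde\theta_j=\theta_j/\lambda$. Suppose that $j\geq j_1$ and $\tilde\theta_j\leq1$.

If $\tilde\theta_{j+1}>9$, trim the portion between the levels $\pm2^{j+1}$ to a geodesic of width $9\cdot2^{j+2}$ which still contains the portion between the levels $\pm2^j$. Its slope is at least $9$, contradicting Lemma \ref{lem:chord}. So $\tilde\theta_{j+1}\leq9$, and \eqref{eq:step} gives $\tilde\theta_{j+1}\leq\tilde\theta_j+Cuj2^{-j/3}$. These errors sum to at most $1/2$, so $\tilde\theta_j\leq1$ for all $j\geq j_1$ by induction.

\emph{Step 3: conclusion.} Since $\Gamma$ is not vertical, $\theta_j\geq c2^{-j}$ for large $j$. So \eqref{eq:step} applies for all large $j$, with a suitable $M$. Hence $\theta_j$ converges to some $\theta\in(0,\infty)$ at the stated rate. By Lemma \ref{lem:straight}, $\Gamma$ is $\theta$-directed. This proves (1).

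For (2), downward induction with \eqref{eq:step} gives $\theta_j(\Gamma_J)/\theta_J(\Gamma_J)=1+O(j2^{-j/3})$ for large $j\leq J$, uniformly in $J$. Thus $\Gamma_J(k)$ is bounded for each $k$, and a subsequence converges pointwise to some $\Gamma$. Weights and passage times are continuous in the parameter and the positions, so $\Gamma$ is a bigeodesic of $W^t$. It satisfies $\theta_j(\Gamma)\to\theta$, and (1) shows that it is $\theta$-directed.
\end{proof}

\section{Appendix 2: Near maximisers of local weight profiles}

Much finer results of the following kind appear in \cite{CHH23}. Since our profiles involve few lines, a crude comparison with Brownian motion is enough.

\begin{lemma}\label{lem:nearmax}
Let $1\leq i,i'\leq r$, $\alpha\in(0,1)$ and $q\geq1$. Consider the set of $y\in[0,1]$ at which $T(-1,-i;y,0)+T(y,0;2,i')$ is within $\alpha$ of its maximum over $[0,1]$. The probability that this set cannot be covered by $q$ intervals of length $\alpha^2$ is at most $C\alpha^{-1}e^{Cr^3-cq}$.
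\end{lemma}
\begin{proof}
First consider a Brownian motion $B$ of variance $2$, with running maximum $M$. Put $s_1=0$ and
\[
s_{j+1}=\inf\{y\geq s_j+\alpha^2:B(y)\geq M(y)-\alpha\}.
\]
Every near maximiser lies in one of the intervals $[s_j,s_j+\alpha^2)$. The events $\{B(s_j+\alpha^2)-B(s_j)>2\alpha\}$ are independent, and have a fixed positive probability. If the $j$th one occurs and $s_j+\alpha^2\leq1$, then there is no near maximiser in $[0,s_j]$. So if more than $q$ of the intervals contain near maximisers, then $q-1$ consecutive events fail. There are at most $\alpha^{-2}+1$ starting indices, so this has probability at most $C\alpha^{-2}e^{-cq}$.

By \cite{OY02}, the process $y\mapsto T(-1,-i;y,0)$ is the top particle of $i$ non-colliding Brownian motions started at zero, observed during the time interval $[1,2]$. Let $\Delta$ be the Vandermonde determinant. At time $1$, the ordered particles have density at most $\Delta^2$ with respect to the standard Gaussian law. Afterwards, they follow the Doob transform by $\Delta$ of independent Brownian motions killed on collision.

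Hence the increments of the top particle have a density with respect to Wiener measure whose $L^2$ norm is at most $\|\Delta(N)\Delta(N+N')\|\leq e^{Cr^3}$. Here $N,N'$ are independent standard Gaussian vectors in $\RR^i$. The second term of the profile is independent of the first and satisfies the same bound. The Cauchy--Schwarz inequality now transfers the Brownian estimate.
\end{proof}

\begin{thebibliography}{CHH23}
\small
\bibitem[ADS24]{ADS24} D. Ahlberg, M. Deijfen and M. Sfragara. From stability to chaos in last-passage percolation. \emph{Bull. Lond. Math. Soc.} 56 (2024).
\bibitem[AHT26]{AHT26} D. Ahlberg, M. Hillairet and E. Toropova. Noise sensitivity in last-passage percolation. arXiv:2601.05361.
\bibitem[BBS20]{BBS20} M. Bal\'azs, O. Busani and T. Sepp\"al\"ainen. Non-existence of bi-infinite geodesics in the exponential corner growth model. \emph{Forum Math. Sigma} 8 (2020).
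\bibitem[BHS22]{BHS22} R. Basu, C. Hoffman and A. Sly. Nonexistence of bigeodesics in planar exponential last passage percolation. \emph{Comm. Math. Phys.} 389 (2022).
\bibitem[Bha25a]{Bha25a} M. Bhatia. Geodesic switches and exceptional times in dynamical Brownian last passage percolation. arXiv:2510.27589.
\bibitem[Bha25b]{Bha25b} M. Bhatia. Near-existence of bigeodesics in dynamical exponential last passage percolation. arXiv:2504.12293.
\bibitem[Bha26a]{Bha26a} M. Bhatia. Geodesic traces in dynamical Brownian last passage percolation. arXiv:2609.35103.
\bibitem[Bha26b]{Bha26b} M. Bhatia. A non-trivial dynamics on the directed landscape. arXiv:2609.35124.
\bibitem[BGS13]{BGS13} E. Broman, C. Garban and J. Steif. Exclusion sensitivity of Boolean functions. \emph{Probab. Theory Related Fields} 155 (2013).
\bibitem[CHH23]{CHH23} J. Calvert, A. Hammond and M. Hegde. Brownian structure in the KPZ fixed point. \emph{Ast\'erisque} 441 (2023).
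\bibitem[Cha14]{Cha14} S. Chatterjee. \emph{Superconcentration and related topics}. Springer, 2014.
\bibitem[DOV22]{DOV22} D. Dauvergne, J. Ortmann and B. Vir\'ag. The directed landscape. \emph{Acta Math.} 229 (2022).
\bibitem[Fun83]{Fun83} T. Funaki. Random motion of strings and related stochastic evolution equations. \emph{Nagoya Math. J.} 89 (1983).
\bibitem[GH24]{GH24} S. Ganguly and A. Hammond. Stability and chaos in dynamical last passage percolation. \emph{Commun. Amer. Math. Soc.} 4 (2024).
\bibitem[GPS10]{GPS10} C. Garban, G. Pete and O. Schramm. The Fourier spectrum of critical percolation. \emph{Acta Math.} 205 (2010).
\bibitem[GV19]{GV19} C. Garban and H. Vanneuville. Exceptional times for percolation under exclusion dynamics. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 52 (2019).
\bibitem[HPS97]{HPS97} O. H\"aggstr\"om, Y. Peres and J. Steif. Dynamical percolation. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 33 (1997).
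\bibitem[LR10]{LR10} M. Ledoux and B. Rider. Small deviations for beta ensembles. \emph{Electron. J. Probab.} 15 (2010).
\bibitem[New95]{New95} C. Newman. A surface view of first-passage percolation. \emph{Proceedings of the ICM (Z\"urich, 1994)}. Birkh\"auser, 1995.
\bibitem[Nua06]{Nua06} D. Nualart. \emph{The Malliavin calculus and related topics}, 2nd ed. Springer, 2006.
\bibitem[OY01]{OY01} N. O'Connell and M. Yor. Brownian analogues of Burke's theorem. \emph{Stochastic Process. Appl.} 96 (2001).
\bibitem[OY02]{OY02} N. O'Connell and M. Yor. A representation for non-colliding random walks. \emph{Electron. Comm. Probab.} 7 (2002).
\bibitem[Ope26]{Ope26} OpenAI. No bigeodesics in planar first-passage percolation. Preprint, github.com/openai/math, 2026.
\bibitem[SS10]{SS10} O. Schramm and J. Steif. Quantitative noise sensitivity and exceptional times for percolation. \emph{Ann. of Math.} 171 (2010).
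\bibitem[SS23]{SS23} T. Sepp\"al\"ainen and E. Sorensen. Global structure of semi-infinite geodesics and competition interfaces in Brownian last-passage percolation. \emph{Probab. Math. Phys.} 4 (2023).
\bibitem[She23]{She23} X. Shen. Independence property of the Busemann function in exactly solvable KPZ models. arXiv:2308.11347.
\bibitem[Uch80]{Uch80} K. Uchiyama. Brownian first exit from and sojourn over one sided moving boundary and application. \emph{Z. Wahrsch. Verw. Gebiete} 54 (1980).
\end{thebibliography}
\end{document}
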